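\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[left=2.2cm,top=2.3cm,right=2.2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Ha}{{\mathcal H}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Cp}{cap}
\DeclareMathOperator{\ucodima}{\overline{co\,dim}_A}

\title[Higher integrability and Hausdorff contents]{Global higher integrability and\\ stability of Hausdorff contents}
\author{Claude}
\date{Autonomous unpublished manuscript}

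\begin{document}

\begin{abstract}
We determine the bounded open sets in $\R^n$ in which solutions of
Dirichlet problems of $p$-Laplace type, classical or fractional, satisfy a
higher integrability estimate up to the boundary. The necessary and sufficient
condition is a reverse inequality between two Hausdorff contents of the
complement. It is strictly weaker than both capacity density and the Hardy
inequality. The proof extends Lewis's self-improvement theorem and constructs one
projection onto Sobolev functions with zero boundary values for a whole range
of exponents. The characterization appears to be new even for the Laplacian.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be a bounded open set with complement $E=\R^n\setminus\Omega$,
and let $0<s\le1$ and $1<p<\infty$. Write $\|Du\|_p=\|\nabla u\|_{L^p(\R^n)}$ if $s=1$, and
\[
\|Du\|_p=\biggl(\int_{\R^n}\int_{\R^n}\frac{|u(x)-u(y)|^p}{|x-y|^{n+sp}}\,dy\,dx\biggr)^{1/p}
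\]
if $s<1$. Let $W^{s,p}_0(\Omega)$ be the closure of $C_c^\infty(\Omega)$ in $W^{s,p}(\R^n)$.
For $\varphi\in W^{s,p}(\R^n)$, let $H\varphi$ be the minimizer of $\|Du\|_p$ in
$\varphi+W^{s,p}_0(\Omega)$. It solves the Dirichlet problem for the classical or
fractional $p$-Laplacian. We say that $\Omega$ has the
\emph{$(s,p)$-higher integrability property} if there are $q>p$ and $C>0$ such that
\begin{equation}\label{e.hi}
\|D(H\varphi)\|_q\le C\|D\varphi\|_q\qquad\text{for every }\varphi\in C_c^\infty(\R^n).
\end{equation}

Interior estimates of this kind require nothing of $\Omega$; see
\cite{Meyers,Gehring} and, for nonlocal equations, \cite{KMS,Schikorra,ABES}.
At the boundary, the standard assumption is that $E$ is thick at all its points and
all scales. Dyda, Lehrb\"ack and V\"ah\"akangas~\cite{DLV} express thickness
by the bound $\ucodima(E)<sp$ for the upper Assouad codimension. They show that this
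bound gives fractional boundary Poincar\'e inequalities and that, up to the end point, it is
equivalent to a localized fractional Hardy inequality. For $s=1$ the same bound amounts to
the $p$-capacity density condition. Under that condition Kilpel\"ainen and Koskela~\cite{KK},
improving on Granlund~\cite{Granlund}, derived global higher integrability from the boundary Poincar\'e
inequality and the self-improvement theorem of Lewis~\cite{Lewis}. This is one of the
principal applications of the theory; see the monograph~\cite{KLV}.
Thickness is not necessary, however. To our knowledge no necessary and
sufficient condition for~\eqref{e.hi} has been known, even for harmonic functions in $\R^3$.

The purpose of this paper is to give such a condition. For $A\subset\R^n$,
$\eta\ge0$ and a ball $B$ of radius $r$, let
\begin{equation}\label{e.content}
h_\eta(A,B)=\inf\biggl\{\sum_i\Bigl(\frac{r_i}{r}\Bigr)^{n-\eta} :
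A\cap B\subset\bigcup_iB(x_i,r_i),\ 0<r_i\le r\biggr\}.
\end{equation}
This is the Hausdorff content of codimension $\eta$ from~\cite[Definition~4.5]{DLV},
normalized to be scale invariant. It increases with $\eta$. We call $A$
\emph{stable at $sp$} if this monotonicity can be reversed across $sp$, in the following sense:
there are $\alpha<sp<\beta$ such that for each $\eps>0$ there is $\delta>0$ for which
\begin{equation}\label{e.stable}
h_\beta(A,B)\ge\eps\quad\Longrightarrow\quad h_\alpha(A,2B)\ge\delta
\qquad\text{for every ball }B.
\end{equation}
Our main result, Theorem~\ref{t.main}, says that
\begin{quote}
\emph{$\Omega$ has the $(s,p)$-higher integrability property if and only if
$E\setminus Z$ is stable at $sp$ for some set $Z$ of zero $(s,p)$-capacity.}
\end{quote}
The set $Z$ has to appear, since the Dirichlet problem does not see it. One can take
$Z=\emptyset$ exactly when, in addition, the boundary values are attained in $W^{s,q}$.
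The theorem holds for all $n\ge1$, $0<s\le1$ and $1<p<\infty$. It also shows that the estimate
for the $p$-Laplacian implies the corresponding estimate for all equations with the same growth and
measurable coefficients.

The condition can be checked by covering arguments. A ball with an inward quadratic cusp has the
property precisely when $sp\ne n-1$. For certain perforated sets, the threshold is the critical
hole size of Cioranescu and Murat~\cite{CM}. The $(s,p)$-Hardy inequality implies
stability, and hence~\eqref{e.hi}, but the converse fails.
Stability also yields interpolation identities for the spaces $W^{s,p}_0(\Omega)$,
and for $p=2$ we prove that it is necessary for them. Interpolation of such
spaces is known to fail on some open sets~\cite{CHM}.

Sufficiency rests on a projection onto $W^{s,p}_0(\Omega)$ that is bounded for all
$\alpha<sp<\beta$ at once. For Ahlfors regular sets, such projections come from the
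extension operator of Jonsson and Wallin~\cite{JW}, and they have been used for interpolation and
elliptic regularity in~\cite{HJKR,BE}. For $s=1$, $p>n$ and arbitrary closed sets, they come from Whitney-type
extensions; see Shvartsman~\cite{Shvartsman}. A stable set can alternate between thick and
thin behavior infinitely many times, and we use a different construction.
The idea of passing from a linear projection to nonlinear estimates is due to Iwaniec and
Sbordone~\cite{IS}. Necessity rests on an extension of Lewis's theorem in which
a lower bound for the capacity is assumed only on certain cubes. For self-improvement of
fractional capacity density and of Hardy inequalities we refer to~\cite{IMV} and~\cite{KZ,EBK}.
Other related topics are the qualitative dependence of $W^{1,p}_0(\Omega)$ on $p$~\cite{HK},
gradient estimates in periodically perforated domains~\cite{Shen}, and Hardy
inequalities with capacitary weights~\cite{CFXYYZ,Hara}.
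Unlike~\cite{DLV}, the present paper is confined to Euclidean spaces.

Section~\ref{s.preli} fixes the notation and collects facts about capacities.
Section~\ref{s.stable} studies stable sets and contains the self-improvement result,
Theorem~\ref{t.lewis}. The projection is constructed in Section~\ref{s.proj}.
Both directions of the characterization, and the results on interpolation, are proved in
Section~\ref{s.hi}. Section~\ref{s.hardy} treats Hardy inequalities and the two examples.

\section{Preliminaries}\label{s.preli}

Throughout, $\Omega\subset\R^n$ is a nonempty bounded open set, $E=\R^n\setminus\Omega$,
$0<s\le1$ and $1<p<\infty$. All our conditions are invariant under dilations, so we assume
that $\diam(\Omega)\le1$. A \emph{dyadic cube} is a half-open dyadic cube $Q$ with side length
$\ell(Q)=2^{-k}\le1$, and $k\ge 0$ is its generation. The ancestor of $Q$ with side length
$2^i\ell(Q)$ is denoted by $Q^{(i)}$. Concentric dilates of balls and cubes are written $\lambda B$ and
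$\lambda Q$, and $u_Q=\fint_Qu\,dx$.

If $s=1$, we let $Du=\nabla u$, and $(Y,m)$ is $\R^n$ with the Lebesgue measure. If $s<1$, we let
\[
Du(x,y)=\frac{u(x)-u(y)}{|x-y|^s},\qquad Y=\R^n\times\R^n,\qquad dm=\frac{dx\,dy}{|x-y|^n}.
\]
In both cases $\|Du\|_p$ is the norm of $Du$ in $L^p(Y)$, and neither $D$ nor $m$ depends on $p$.
We abbreviate $W^{s,p}=W^{s,p}(\R^n)$ and $W_0^{s,p}=W_0^{s,p}(\Omega)$.
If $u=0$ almost everywhere in $E$, then the Friedrichs inequality $\|u\|_p\le C\|Du\|_p$ holds.
For pairwise disjoint cubes $P$, the classical or fractional Poincar\'e inequality gives
\begin{equation}\label{e.poinc}
\sum_P\ell(P)^{n-sp}\biggl(\fint_P|u-u_P|\,dx\biggr)^p\le C\|Du\|_p^p.
\end{equation}
If $s<1$ and $a_k=\|f_k\|_p+2^{-k}\|\nabla f_k\|_p$, then
\begin{equation}\label{e.sum}
\biggl\|\sum_{k\ge0}f_k\biggr\|_{W^{s,p}}^p\le C\sum_{k\ge0}2^{ksp}a_k^p.
\end{equation}
This follows from $\|f_k(\cdot+h)-f_k\|_p\le2\min\{1,2^k|h|\}a_k$ and Young's inequality for sequences.

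For each cube $Q$, let $0\le\zeta_Q\le1$ be a smooth function which equals one on $Q$ and is supported
in the interior of $3Q$. We take these functions to be translates and dilates of each other. Then
\begin{equation}\label{e.cutoff}
\|D\zeta_Q\|_p\le C\ell(Q)^{n/p-s},\qquad
\|D(\zeta_Qw)\|_p\le C\bigl(\|Dw\|_p+\ell(Q)^{-s}\|w\|_p\bigr).
\end{equation}

The capacity $\Cp_{s,p}(K)$ of $K\subset\R^n$ is the infimum of $\|w\|_p^p+\|Dw\|_p^p$ over
all $w\in W^{s,p}$ such that $w\ge1$ in a neighborhood of $K$. It is countably subadditive. Sets of zero
capacity are called $(s,p)$-polar, or just polar, and \emph{quasieverywhere} means outside a polar set.
We need the following standard facts; see~\cite[Chapters~4--6 and Theorems~9.1.3 and~10.1.1]{AH}.
\begin{itemize}
\item[(P1)] If $sp>n$, only the empty set is polar. If $sp\le n$, sets of finite
$\Ha^{n-sp}$-measure are polar, and polar sets have Hausdorff dimension at most $n-sp$.
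\item[(P2)] Quasievery point is a Lebesgue point of a given $u\in W^{s,p}$, and we always use the
Lebesgue values. A convergent sequence in $W^{s,p}$ has a subsequence that converges
to the same limit quasieverywhere.
\item[(P3)] A function $u\in W^{s,p}$ belongs to $W^{s,p}_0$ if and only if $u=0$ quasieverywhere on $E$.
\end{itemize}
The scale invariant capacity of $E$ near a dyadic cube $Q$ is
\[
\gamma(Q)=\Cp_{s,p}\bigl(\ell(Q)^{-1}(E\cap3Q)\bigr).
\]
If $\gamma(Q)<\delta$, then truncation and scaling give a function $0\le w\le1$ such that
\begin{equation}\label{e.test}
w=1\text{ near }E\cap3Q,\qquad \|Dw\|_p^p+\ell(Q)^{-sp}\|w\|_p^p<\delta\,\ell(Q)^{n-sp}.
\end{equation}
Note that $\zeta_P(1-w)\in W^{s,p}_0$ for every dyadic cube $P\subset Q$.

The next lemma gains a factor $L^{-p}$ in the usual covering estimate when a set is covered $L$ times.

\begin{lemma}\label{l.cover}
Let $\mathcal C$ be a set of dyadic cubes and let $L\ge1$. If every point of $K$ belongs to $18P$ for at
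least $L$ cubes $P\in\mathcal C$, then
\[
\Cp_{s,p}(K)\le C(n,s,p)L^{-p}\sum_{P\in\mathcal C}\ell(P)^{n-sp}.
\]
\end{lemma}

\begin{proof}
Let $f_k$ be the sum of the functions $\zeta_{19P}$ over the cubes $P\in\mathcal C$ of generation $k$, and
let $U_k$ be its support. Then $f_k+2^{-k}|\nabla f_k|\le C\chi_{U_k}$. Hence $w=\sum_kf_k$ satisfies
\[
\|w\|_{W^{s,p}}^p\le C\sum_k2^{ksp}|U_k|\le C\sum_{P\in\mathcal C}\ell(P)^{n-sp}.
\]
For $s<1$ the first inequality is~\eqref{e.sum}. For $s=1$ it follows from
$(\sum_k2^k\chi_{U_k})^p\le2^p\sum_k2^{kp}\chi_{U_k}$. Finally, $w/L\ge1$ in a neighborhood of $K$.
\end{proof}

\section{Stable sets and self-improvement}\label{s.stable}

The contents in~\eqref{e.content} satisfy
\begin{equation}\label{e.monotone}
|A\cap B|/|B|\le h_\alpha(A,B)\le h_\beta(A,B)\le1,\qquad 0\le\alpha\le\beta.
\end{equation}

\begin{definition}\label{d.stable}
Let $0<\alpha<\beta$. A set $A\subset\R^n$ is \emph{$(\alpha,\beta)$-stable} if for every $\eps>0$
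there is $\delta>0$ such that~\eqref{e.stable} holds. It is \emph{stable at $\eta$} if it is
$(\alpha,\beta)$-stable for some $\alpha<\eta<\beta$.
\end{definition}

If $\eta\ge n$, then $h_\eta(A,B)=1$ whenever $B$ meets $A$. Thus every set is stable at $sp$ when $sp>n$.
If $\ucodima(E)<\alpha$, then $h_\alpha(E,B)$ is bounded from below for balls centered in $E$,
by~\cite[Lemma~5.1]{Lehrback}. In that case $E$ is $(\alpha,\beta)$-stable for every $\beta>\alpha$.

For $A\subset\R^n$, $\beta>0$ and a dyadic cube $Q$, let $\cN(Q)$ be the infimum of
$\sum_i\ell(Q_i)^{n-\beta}$ over all covers of $A\cap Q$ by dyadic cubes $Q_i\subset Q$.
We say that $Q$ is \emph{saturated}, with respect to $A$ and $\beta$, if $\cN(Q)=\ell(Q)^{n-\beta}$.
Saturated cubes meet $A$, and the converse holds if $\beta\ge n$.
The family of maximal saturated cubes contained in a dyadic cube $R$ is denoted by $\cM(R)$.
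The following packing property holds for every set $A$.

\begin{lemma}\label{l.packing}
For every dyadic cube $R$,
\begin{equation}\label{e.packing}
\sum_{Q\in\cM(R)}\ell(Q)^{n-\beta}\le\ell(R)^{n-\beta}.
\end{equation}
The part of $A\cap R$ not covered by $\cM(R)$ is empty if $\beta\ge n$, and it has finite
$\Ha^{n-\beta}$-measure if $\beta<n$. In particular, it is $(s,p)$-polar whenever $sp<\beta$.
\end{lemma}

\begin{proof}
The case $\beta\ge n$ is clear, so let $\beta<n$. The number $\cN(Q)$ is the minimum of
$\ell(Q)^{n-\beta}$ and the sum of $\cN$ over the children of $Q$. Hence it equals that sum if $Q$ is not
saturated. Subdivide $R$ repeatedly, stopping at saturated cubes or after $k$ steps. This gives
\[
\ell(R)^{n-\beta}\ge\cN(R)=\sum_{\substack{Q\in\cM(R)\\ \ell(Q)\ge2^{-k}\ell(R)}}\ell(Q)^{n-\beta}+\sum_P\cN(P),
\]
where $P$ runs over the remaining cubes of side length $2^{-k}\ell(R)$. The last sum shows that the uncovered
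part of $A\cap R$ has a cover by cubes of side length at most $2^{-k}\ell(R)$ with
$\sum_i\ell(Q_i)^{n-\beta}\le2\ell(R)^{n-\beta}$. Both claims follow as $k\to\infty$.
\end{proof}

Stability provides measures of higher dimension near the saturated cubes.

\begin{lemma}\label{l.frostman}
Let $A\subset E$ be $(\alpha,\beta)$-stable. There is $C>0$ with the following property. If $Q$ is saturated, or if $\ell(Q)=1$,
then there is a probability measure $\nu_Q$ on $E\cap3Q$ such that
\begin{equation}\label{e.frostman}
\nu_Q(P)\le C\Bigl(\frac{\ell(P)}{\ell(Q)}\Bigr)^{n-\alpha}
\quad\text{for all dyadic cubes $P$ with }\ell(P)\le\ell(Q).
\end{equation}
\end{lemma}

\begin{proof}
If $\ell(Q)=1$, take the normalized Lebesgue measure on $E\cap3Q$. Otherwise, cover $Q$ by a bounded number of
balls of radius $\ell(Q)/4$ centered in $Q$. Every ball of at most this radius is covered by $2^n$
dyadic cubes of comparable size, with side length at most $\ell(Q)$. Since $Q$ is saturated, one of the
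balls $B$ covering $Q$ therefore has $h_\beta(A,B)\ge c(n,\beta)$. Thus $h_\alpha(E,2B)\ge\delta$, with $\delta$ independent of $Q$.
If $\alpha<n$, apply Frostman's lemma~\cite[Theorem~8.8]{Mattila} to $E\cap\overline{2B}$.
If $\alpha\ge n$, take a point mass.
\end{proof}

In the other direction, stability follows if the saturated cubes branch fast enough.

\begin{lemma}\label{l.branch}
Let $sp\le n$ and $\beta>sp$, and let $A\subset E$ be such that $E\setminus A$ is polar. Assume that there is $N$ with the following
property. For each saturated cube $Q$ there is a family $\cG(Q)$ of saturated cubes $P\subset3Q$ such that
the cubes $6P$ are pairwise disjoint,
\[
2^{-N}\le\frac{\ell(P)}{\ell(Q)}\le\frac12,\qquad\text{and}\qquad
\sum_{P\in\cG(Q)}\Bigl(\frac{\ell(P)}{\ell(Q)}\Bigr)^{n-sp}\ge2.
\]
Then there is $0<\alpha<sp$ such that $A$ is $(\alpha,\beta')$-stable for every $sp<\beta'<\beta$.
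\end{lemma}

\begin{proof}
Increasing $N$, we may assume that $\alpha=sp-1/N$ is positive. Then
$\sum_{P\in\cG(Q)}\ell(P)^{n-\alpha}\ge\ell(Q)^{n-\alpha}$. Moreover, $6P\subset6Q$ for $P\in\cG(Q)$.

Fix a saturated cube $Q$ and iterate $\cG$ to obtain a tree with root $Q$. Give the root unit mass, and
divide the mass of each cube among its successors $P$ in proportion to $\ell(P)^{n-\alpha}$. A cube $P$ of
the tree receives mass at most $(\ell(P)/\ell(Q))^{n-\alpha}$. All these cubes meet the closed set $E$, so each branch converges
to a point of $E\cap\overline{6Q}$. We obtain a probability measure $\nu$ on this set.
Given $0<\rho<\ell(Q)$, stop each branch at its first cube $P$ with $\ell(P)\le\rho$. The stopping cubes satisfy
$\ell(P)>2^{-N}\rho$, and their dilates $6P$ are disjoint. A ball of radius $\rho$ thus meets a bounded number of the
cubes $\overline{6P}$, and so
\begin{equation}\label{e.cantor}
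\nu(B(x,\rho))\le C(\rho/\ell(Q))^{n-\alpha}\qquad\text{for all }x\in\R^n,\ \rho>0.
\end{equation}
In particular $\nu(E\setminus A)=0$, by (P1).

Now let $B$ be a ball of radius $r$ with $h_{\beta'}(A,B)\ge\eps$. If $r>2$, then $h_\alpha(A,2B)\ge1/2$
by~\eqref{e.monotone}. Otherwise consider the dyadic cubes $R$ that meet $B$ and satisfy
$r/(20\sqrt n)<\ell(R)\le r/(10\sqrt n)$. By Lemma~\ref{l.packing},
\[
\eps\le C\sum_R\sum_{Q\in\cM(R)}\Bigl(\frac{\ell(Q)}r\Bigr)^{n-\beta'}
\le C\max_R\max_{Q\in\cM(R)}\Bigl(\frac{\ell(Q)}r\Bigr)^{\beta-\beta'}.
\]
Hence there is a saturated cube $Q$ with $\overline{6Q}\subset2B$ and $\ell(Q)\ge c(\eps)r$.
Now~\eqref{e.cantor} gives $h_\alpha(A,2B)\ge\delta(\eps)>0$.
\end{proof}

We can now prove the self-improvement result. If $A=E$ and $\beta>n$, its hypothesis is the
capacity density condition, and its conclusion is Lewis's theorem in terms of contents.

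\begin{theorem}\label{t.lewis}
Let $sp\le n$ and $\beta>sp$, and let $A\subset E$ be such that $E\setminus A$ is polar. Assume that there is $\delta>0$
such that $\gamma(Q)\ge\delta$ for every cube $Q$ that is saturated with respect to $A$ and $\beta$.
Then there is $0<\alpha<sp$ such that $A$ is $(\alpha,\beta')$-stable for every $sp<\beta'<\beta$.
\end{theorem}

\begin{proof}
We verify the assumption of Lemma~\ref{l.branch}. Let $Q$ be saturated. After a dilation, $\ell(Q)=1$.
For $k\ge1$, let $\cM_k$ be the union of the families $\cM(R)$ over the dyadic cubes $R\subset3Q$ of generation $k$.
By Lemma~\ref{l.packing}, $\cM_k$ covers quasievery point of $E\cap3Q$, and for $k'>k$
\[
\sum_{P\in\cM_k,\ \ell(P)\le2^{-k'}}\ell(P)^{n-sp}\le3^n2^{k\beta}2^{-k'(\beta-sp)}.
\]
Let $L$ be a large integer. Choose $1=k_1<\dots<k_{L+1}=N$, independently of $Q$, so that the right-hand side
is at most $L^{-2}$ when $(k,k')=(k_i,k_{i+1})$. Call the cubes of $\cM_{k_i}$ with side length at most
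$2^{-k_{i+1}}$ small. By Lemma~\ref{l.cover}, the union of all small cubes, for $1\le i\le L$, has capacity at most $C/L$.

The other cubes of $\cM_{k_i}$ form a finite family. Selecting greedily in order of decreasing size, we find a subfamily
$\cG_i$ such that the cubes $6P$, $P\in\cG_i$, are disjoint and the cubes $18P$ cover the finite family.
The families $\cG_1,\dots,\cG_L$ use different generations. Quasievery point of $E\cap3Q$ outside the small cubes
therefore lies in $18P$ for at least $L$ cubes $P\in\bigcup_i\cG_i$. Lemma~\ref{l.cover} gives
\[
\delta\le\gamma(Q)\le\frac CL+CL^{1-p}\max_{1\le i\le L}\sum_{P\in\cG_i}\ell(P)^{n-sp}.
\]
Since $p>1$, the maximum is at least $2$ if $L=L(n,s,p,\delta)$ is large. We let $\cG(Q)$ be a family attaining it.
\end{proof}

\section{Projections onto functions with zero boundary values}\label{s.proj}

In this section we extend the values of a function from $E$ to $\R^n$ by interpolating on
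finer and finer grids. New values are read from $E$ only near saturated cubes. The exponent $\alpha$ controls
the error in these readings, and the exponent $\beta$ controls the cost of long passages through unsaturated cubes.

\begin{theorem}\label{t.proj}
Let $A\subset E$ be $(\alpha,\beta)$-stable, with $|E\setminus A|=0$. There is a linear operator $T$ on
$C_c^\infty(\R^n)$ with the following properties, for all $0<s\le1$ and $1<p<\infty$ such that $\alpha<sp<\beta$.
It extends to a bounded operator on $W^{s,p}$, it is the identity on $W^{s,p}_0$, and
\begin{equation}\label{e.proj}
\|DTu\|_p\le C\|Du\|_p.
\end{equation}
If $E\setminus A$ is $(s,p)$-polar, then $T$ is a projection of $W^{s,p}$ onto $W^{s,p}_0$.
\end{theorem}

\begin{proof}
\emph{Step 1: Construction.}
Let $\cF$ consist of the saturated cubes and all cubes of generation zero. Lemma~\ref{l.frostman} gives a measure $\nu_Q$ for each
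$Q\in\cF$. A point $z\in2^{-k}\Z^n$ is \emph{$k$-marked} if $z\in\overline{3Q}$ for some $Q\in\cF$ of generation $k$.
In that case we choose one such $Q$ and put $\nu_{k,z}=\nu_Q$. All points of $\Z^n$ are $0$-marked.

Let $u\in C_c^\infty(\R^n)$. For $k\ge0$, let $S_ku$ be the continuous function that is affine in each variable
separately on each cube of generation $k$, and whose values at $z\in2^{-k}\Z^n$ are
\[
S_ku(z)=\begin{cases}\int u\,d\nu_{k,z},&\text{if $z$ is $k$-marked},\\ S_{k-1}u(z),&\text{otherwise.}\end{cases}
\]
On a closed cube of generation $k$, the values of $S_ku$ are convex combinations of its values at the vertices.
If none of the vertices is $k$-marked, then $S_ku=S_{k-1}u$ on that cube. In Steps 2--4 we show that
\begin{equation}\label{e.uniform}
\sup_k\|DS_ku\|_p\le C\|Du\|_p.
\end{equation}

\emph{Step 2: Local estimates.}
Let $t=p$ if $s<1$, and fix $\max\{1,\alpha\}<t<p$ if $s=1$. For a dyadic cube $R$, write $R^*=11R$ and
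\[
\omega(R)=\fint_{R^*}|u-u_{R^*}|\,dx,\qquad
\sigma(R)=\sum_{j\ge0}\Biggl(2^{-j(n-\alpha)}\sum_{\substack{P\subset R^*\\ \ell(P)=2^{-j}\ell(R)}}\omega(P)^t\Biggr)^{1/t},
\]
where the cubes $P$ are dyadic. Note that $\omega(R)\le\sigma(R)$. For $x\in R^*$, let $P_j(x)$ be the dyadic cube
of side length $2^{-j}\ell(R)$ containing $x$. Telescoping gives
\[
|u(x)-u_{R^*}|\le C\omega(R)+C\sum_{j\ge0}\omega(P_j(x)).
\]
Suppose that $R$ has generation $k$ and $z\in\overline{5R}$ is $k$-marked. Then $\nu_{k,z}$ is carried by $R^*$.
We integrate the last inequality and use H\"older's inequality and~\eqref{e.frostman}, obtaining
\begin{equation}\label{e.trace}
|S_ku(z)-u_{R^*}|\le C\sigma(R).
\end{equation}

For $Q\in\cF$, let $\widehat Q$ be the smallest cube of $\cF$ that strictly contains $Q$, with $\widehat Q=Q$ if $\ell(Q)=1$.
For $i\ge0$ put
\[
\cF_i=\{Q\in\cF:\ell(\widehat Q)\ge2^i\ell(Q)\},\qquad\text{and let}\qquad
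\Delta(Q)=\sum_{i\,:\,Q\in\cF_i}\sigma(Q^{(i)}).
\]
Thus $\Delta(Q)$ is the sum of $\sigma(R)$ over the chain $Q\subset R\subset\widehat Q$.
We claim that if $Q\in\cF$ has generation $k$, then
\begin{equation}\label{e.local}
|S_ku-u_{Q^*}|+|S_{k-1}u-u_{Q^*}|\le C\Delta(Q)\qquad\text{on }\overline{5Q},
\end{equation}
where the second term is omitted if $k=0$.

For $k=0$ this follows from~\eqref{e.trace}. Let $k\ge1$. In the generation of $\widehat Q$, all grid points
in the closure of $3\widehat Q$ are marked. If $Q\subset R\subsetneq\widehat Q$ and $R$ has generation $j$, then
$\overline{5R}\subset\overline{3R^{(1)}}$. Hence each value of $S_ju$ on $\overline{5R}$ is a convex combination of its values at
$j$-marked points of $\overline{5R}$ and of values of $S_{j-1}u$ on $\overline{3R^{(1)}}$. By induction along the chain,
the values of $S_ku$ and $S_{k-1}u$ on $\overline{5Q}$ are convex combinations of numbers that satisfy~\eqref{e.trace}
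for some $R$ in the chain. Since $|u_{R^*}-u_{Q^*}|\le C\Delta(Q)$ for every such $R$, the claim follows.

Observe also that if $i\ge1$ and $Q\in\cF_i$, then $Q\in\cM(Q^{(i-1)})$.

\emph{Step 3: The case $s<1$.}
By Minkowski's inequality and the bounded overlap of the cubes $R^*$ in each generation,
\[
\biggl(\sum_R\ell(R)^{n-sp}\sigma(R)^p\biggr)^{1/p}
\le C\sum_{j\ge0}2^{-j(sp-\alpha)/p}\biggl(\sum_P\ell(P)^{n-sp}\omega(P)^p\biggr)^{1/p}\le C\|Du\|_p.
\]
In the last step we used $\omega(P)^p\le C\ell(P)^{-2n}\int_{P^*}\int_{P^*}|u(x)-u(y)|^p\,dy\,dx$ and summed a geometric series.
By~\eqref{e.packing}, for a given $R$ there are at most $C2^{i(n-\beta)}$ cubes $Q\in\cF_i$ with $Q^{(i)}=R$. Therefore
\begin{equation}\label{e.delta}
\biggl(\sum_{Q\in\cF}\ell(Q)^{n-sp}\Delta(Q)^p\biggr)^{1/p}
\le C\sum_{i\ge0}2^{-i(\beta-sp)/p}\biggl(\sum_R\ell(R)^{n-sp}\sigma(R)^p\biggr)^{1/p}\le C\|Du\|_p.
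\end{equation}
For $j\ge1$, the function $f_j=S_ju-S_{j-1}u$ vanishes outside the cubes $5Q$, where $Q\in\cF$ has generation $j$.
On such a cube, \eqref{e.local} gives $|f_j|+2^{-j}|\nabla f_j|\le C\Delta(Q)$. Now~\eqref{e.sum} and~\eqref{e.delta} show that
$\|D(S_ku-S_0u)\|_p\le C\|Du\|_p$.

From~\eqref{e.local}, \eqref{e.delta} and the fractional Poincar\'e inequality at unit scale, we also have
$\|S_0u-u\|_p+\|\nabla S_0u\|_p\le C\|Du\|_p$. To estimate $\|DS_0u\|_p$, use the gradient bound for $|x-y|<1$
and compare with $u$ for $|x-y|\ge1$. This proves~\eqref{e.uniform}.

\emph{Step 4: The case $s=1$.}
Here we need a stronger form of the packing estimate. For every dyadic cube $R$ and every $i\ge2$,
\begin{equation}\label{e.carleson}
\sum_{Q\in\cF_i,\ Q^{(i)}\subset R}|Q|\le C2^{-i\beta}|R|.
\end{equation}
To see this, assign to each $Q$ in the sum the largest dyadic cube $J$ with $Q\subset J\subset R$ and $J\subsetneq\widehat Q$.
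Then $J\supset Q^{(i-1)}$, the cube $J$ is not saturated, and $Q\in\cM(J)$. By~\eqref{e.packing}, the cubes assigned to
a given $J$ have total measure at most $2^{-(i-1)\beta}|J|$. For the same reason, the set
$J'=J\setminus\bigcup_{P\in\cM(J)}P$ has measure at least $(1-2^{-\beta})|J|$.
If $J_1\subsetneq J_2$ both occur, then the parent of $J_1$ belongs to $\cF$ and is contained in $J_2$, so that $J_1\cap J_2'=\emptyset$.
The sets $J'$ are thus pairwise disjoint. Hence $\sum_J|J|\le C|R|$, and~\eqref{e.carleson} follows.

Let $g=(M|\nabla u|^t)^{1/t}$, where $M$ is the noncentered maximal operator over cubes. Since $t<p$, we have
$\|g\|_p\le C\|\nabla u\|_p$. The Poincar\'e inequality gives
\[
\sigma(R)\le C\ell(R)\sum_{j\ge0}2^{-j(t-\alpha)/t}\biggl(\fint_{21R}|\nabla u|^t\,dx\biggr)^{1/t}\le C\ell(R)\inf_{5R}g.
\]
Let $x$ be an interior point of a cube of generation $k$. Let $j\le k$ be the last generation in which the cube containing $x$
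has a $j$-marked vertex. This cube lies in $5Q$ for some $Q\in\cF$ of generation $j$, and $S_ku=S_ju$ near $x$.
By~\eqref{e.local},
\[
|\nabla S_ku(x)|\le C\frac{\Delta(Q)}{\ell(Q)}\le Cg(x)+C\sum_{i\ge2}2^ig_i(x),\qquad\text{where }\
g_i=\sup_{P\in\cF_i}\Bigl(\inf_{P^{(i)}}g\Bigr)\chi_{5P}.
\]
Applying~\eqref{e.carleson} to the maximal dyadic cubes contained in $\{g>\lambda\}$, we obtain
\[
|\{g_i>\lambda\}|\le C2^{-i\beta}|\{g>\lambda\}|\qquad\text{for every }\lambda>0.
\]
Thus $\|g_i\|_p\le C2^{-i\beta/p}\|g\|_p$. Since $p<\beta$, inequality~\eqref{e.uniform} follows.

\emph{Step 5: Passage to the limit.}
The functions $S_ku$ are uniformly bounded and supported in a fixed compact set. Fix a free ultrafilter on the
nonnegative integers, and let $Su$ be the weak limit of $S_ku$ in $L^2$ along it. The operator $S$ is linear and independent of $s$ and $p$.
By~\eqref{e.uniform} and reflexivity, $Su$ is also the weak limit in $W^{s,p}$. Hence $Tu=u-Su$ satisfies~\eqref{e.proj}.
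If $u\in C_c^\infty(\Omega)$, then $S_ku=0$ for all $k$, and $Tu=u$.

Suppose that $x\in Q$, where $Q\in\cF$ has generation $j$. For all $k\ge j$, the number $S_ku(x)$ lies between the infimum and
the supremum of $u$ on $Q^*$. Therefore $S_ku(x)\to u(x)$ whenever $x$ belongs to infinitely many saturated cubes.
By Lemma~\ref{l.packing}, this is the case for quasievery $x\in A$. By Mazur's lemma, $Su$ is the norm limit, as $K\to\infty$, of
convex combinations of the functions $S_ku$ with $k\ge K$. Now (P2) shows that $Tu=0$ quasieverywhere on $A$.
In particular $Tu=0$ almost everywhere in $E$, so that $\|Tu\|_p\le C\|Du\|_p$, and $T$ extends to $W^{s,p}$ by density.
If $E\setminus A$ is polar, then (P3) shows that $T$ maps into $W^{s,p}_0$.
\end{proof}

The extensions of $T$ to two of these spaces agree on their intersection, since $C_c^\infty(\R^n)$ is dense in it.

\section{Higher integrability and interpolation}\label{s.hi}

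We begin with sufficiency. The formulation below covers boundary data, right-hand sides in divergence form and
measurable coefficients at the same time. The proof is a level set version of the commutator argument of
Iwaniec and Sbordone~\cite{IS}. It applies to systems as well, by using the projection in each component.

\begin{theorem}\label{t.sufficient}
Assume that $E\setminus Z$ is stable at $sp$ for some $(s,p)$-polar set $Z$, and let $\Lambda\ge1$. Then there are
$\eps_0>0$ and $C>0$ with the following property. Let $u\in W^{s,p}_0$ and $0\le f\in L^p(Y)$. Let $\cA$ be
a measurable field on $Y$ such that
\begin{equation}\label{e.structure}
|\cA|\le\Lambda(|Du|+f)^{p-1},\qquad \cA\cdot Du\ge\Lambda^{-1}|Du|^p-\Lambda f^p,
\end{equation}
and $\int_Y\cA\cdot Dv\,dm=0$ for every $v\in W^{s,p}_0$. Then
\[
\|Du\|_q\le C\|f\|_q\qquad\text{whenever }p<q\le p+\eps_0.
\]
\end{theorem}

\begin{proof}
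Let $T$ be the operator of Theorem~\ref{t.proj} for $A=E\setminus Z$. Fix $1<p_0<p<p_1$ with $\alpha<sp_0$ and $sp_1<\beta$.

We first turn $T$ into a projection on $L^p(Y)$. We have $D^*D=c(-\Delta)^s$ for a constant $c>0$. The operator
$\Pi_0=c^{-1}D(-\Delta)^{-s}D^*$ is bounded on $L^t(Y)$ for every $1<t<\infty$, and $\Pi_0Dv=Dv$ for $v\in W^{s,t}$.
For $s=1$ this is the boundedness of the Riesz transforms. For $s<1$, the seminorm $\|Dv\|_t$ is equivalent to that of
$\dot B^s_{t,t}$. Hence $D^*$ maps $L^t(Y)$ to $\dot B^{-s}_{t,t}$ by duality, and $(-\Delta)^{-s}$ maps the latter space onto $\dot B^s_{t,t}$;
see~\cite[Chapter~5]{Triebel}. If $F\in L^p\cap L^t$, then truncation in frequency and then in space gives $v_j\in C_c^\infty(\R^n)$
such that $Dv_j\to\Pi_0F$ in both $L^p$ and $L^t$. By~\eqref{e.proj}, the formula $\Pi F=\lim_jDTv_j$
defines a bounded projection of $L^p(Y)$ onto the closed subspace $DW^{s,p}_0$. It satisfies
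\[
\|\Pi F\|_{p_i}\le C\|F\|_{p_i}\qquad\text{for }F\in L^p\cap L^{p_i},\quad i=0,1.
\]

Let $U=|Du|+f$ and $\lambda>0$. Split $Du=b+g$, where $b=\chi_{\{U>\lambda\}}Du$. Since $\Pi Du=Du$, we can write
\[
G=(I-\Pi)b=-(I-\Pi)g.
\]
With $V=U/\lambda$, these two expressions give
\[
\int_Y|G/\lambda|^{p_0}\,dm\le C\int_{\{V>1\}}V^{p_0}\,dm,\qquad
\int_Y|G/\lambda|^{p_1}\,dm\le C\int_{\{V\le1\}}V^{p_1}\,dm.
\]
We use Young's inequality $V^{p-1}|G/\lambda|\le V^{(p-1)p_i'}+|G/\lambda|^{p_i}$, with $i=0$ where $V\le1$ and with
$i=1$ where $V>1$. Since $(p-1)p_1'<p<(p-1)p_0'$, there is $\tau=\tau(p_0,p,p_1)>0$ such that
\[
\int_YU^{p-1}|G|\,dm\le C\int_YU^p\min\{U/\lambda,\lambda/U\}^\tau\,dm.
\]
Testing the equation with $\Pi b\in DW^{s,p}_0$ gives $\int_Y\cA\cdot b\,dm=\int_Y\cA\cdot G\,dm$. Hence, by~\eqref{e.structure},
\begin{equation}\label{e.level}
\int_{\{U>\lambda\}}U^p\,dm\le C\int_{\{U>\lambda\}}f^p\,dm+C\int_YU^p\min\{U/\lambda,\lambda/U\}^\tau\,dm.
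\end{equation}

Let $0<\eps\le\tau/2$, $N>0$ and $U_N=\min\{U,N\}$. Multiply~\eqref{e.level} by $\eps\lambda^{\eps-1}$ and integrate over $0<\lambda<N$.
Since
\[
\int_0^N\lambda^{\eps-1}\min\{U/\lambda,\lambda/U\}^\tau\,d\lambda\le\frac3\tau\,U_N^\eps,
\]
we obtain
\[
\int_YU^pU_N^\eps\,dm\le C\int_Yf^pU_N^\eps\,dm+C\eps\int_YU^pU_N^\eps\,dm,
\]
with $C$ independent of $\eps$ and $N$. The left-hand side is finite, so the last term can be absorbed when $\eps\le\eps_0$ is small.
For $K\ge1$ we have $f^pU_N^\eps\le K^{-p}U^pU_N^\eps+K^\eps f^{p+\eps}$. Choose $K$ large, absorb once more, and let $N\to\infty$.
This proves the claim with $q=p+\eps$.
\end{proof}

For the converse, it is enough to have higher integrable extensions whose energy is comparable to the minimal one.

\begin{theorem}\label{t.converse}
Let $q>p$ and $C_0\ge1$. Assume that for every $\varphi\in C_c^\infty(\R^n)$ there is $v\in\varphi+W^{s,p}_0$ such that
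\begin{equation}\label{e.two}
\|Dv\|_p\le C_0\|D(H\varphi)\|_p\qquad\text{and}\qquad\|Dv\|_q\le C_0\|D\varphi\|_q.
\end{equation}
Then $E\setminus Z$ is stable at $sp$ for some $(s,p)$-polar set $Z$. If $v$ can always be chosen so that also $v-\varphi\in W^{s,q}_0$,
then $E$ is stable at $sp$.
\end{theorem}

\begin{proof}
We may assume that $sp\le n$. For each dyadic cube $Q$, let $v^Q$ be the function associated with $\varphi=\zeta_Q$.
Let $A$ be the set of those $x\in E$ at which every $v^Q$ has the Lebesgue value $\zeta_Q(x)$. By (P2) and (P3), the set $Z=E\setminus A$ is polar.
Under the additional assumption it is $(s,q)$-polar, so that $h_\eta(A,B)=h_\eta(E,B)$ for $\eta<sq$, by (P1).
It therefore suffices to prove that $A$ is stable at $sp$.

If $w$ is as in~\eqref{e.test}, then $\zeta_Qw\in\zeta_Q+W^{s,p}_0$. Thus minimality of $H\zeta_Q$,
together with~\eqref{e.cutoff} and~\eqref{e.two}, gives
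\begin{equation}\label{e.smallp}
\ell(Q)^{s-n/p}\|Dv^Q\|_p\le C\gamma(Q)^{1/p},\qquad \ell(Q)^{s-n/q}\|Dv^Q\|_q\le C.
\end{equation}
Define $t\in(p,q)$ by $2/t=1/p+1/q$. H\"older's inequality yields
\begin{equation}\label{e.smallt}
\ell(Q)^{s-n/t}\|Dv^Q\|_t\le C\gamma(Q)^{1/(2p)}.
\end{equation}

Assume first that $sp<n$. Fix $sp<\beta<\min\{n,st\}$, let $Q$ be saturated with respect to $A$ and $\beta$, and write $v=v^Q$.
By Theorem~\ref{t.lewis}, it is enough to bound $\gamma(Q)$ from below. The Sobolev inequality gives
$|v_Q|\le C\ell(Q)^{s-n/p}\|Dv\|_p$. If $|v_Q|\ge1/2$, the bound follows from~\eqref{e.smallp}.

Otherwise we argue as in~\cite[Lemma~4.6]{DLV}. At each $x\in A\cap Q$ the function $v$ has the Lebesgue value one, so
\[
\frac12\le2^n\sum_{x\in P\subset Q}\fint_P|v-v_P|\,dy,
\]
where the sum is over dyadic cubes. By comparison with a geometric series, one of these cubes satisfies
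\[
\biggl(\fint_P|v-v_P|\,dy\biggr)^t\ge c\Bigl(\frac{\ell(P)}{\ell(Q)}\Bigr)^{st-\beta}.
\]
The maximal dyadic cubes $P\subset Q$ with this property are disjoint and cover $A\cap Q$. Since $Q$ is saturated,
\eqref{e.poinc} with exponent $t$ gives
\[
\ell(Q)^{n-\beta}\le\sum_P\ell(P)^{n-\beta}\le C\ell(Q)^{st-\beta}\|Dv\|_t^t.
\]
The lower bound for $\gamma(Q)$ now follows from~\eqref{e.smallt}.

It remains to consider $sp=n$. Let $x\in A$ and $0<\rho\le1$, and let $r$ be the distance from $x$ to $A\setminus B(x,\rho)$.
Then $\rho\le r\le3$, because $\diam(\Omega)\le1$ and $|Z|=0$. Choose $y\in A$ with $r\le|x-y|\le2r$, and a dyadic cube $Q\ni x$ with
$r/(8\sqrt n)<\ell(Q)\le r/(4\sqrt n)$. Then $3Q\subset B(x,r)$, so $v^Q(x)=1$ and $v^Q(y)=0$.
Since $st>n$, Morrey's inequality gives $1\le Cr^{s-n/t}\|Dv^Q\|_t$. As $A\cap3Q\subset B(x,\rho)$, we conclude from~\eqref{e.smallt} that
\[
c\le\gamma(Q)\le\Cp_{s,p}\bigl(B(0,8\sqrt n\,\rho/r)\bigr).
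\]
Points are polar, so the right-hand side tends to zero with $\rho/r$. Hence there is a constant $K\ge1$ such that for all $x\in A$ and $0<\rho\le1$
some $y\in A$ satisfies $\rho\le|x-y|\le K\rho$.

Now fix $\beta>n$ and let $Q$ be saturated. Take $x\in A\cap Q$, and choose $y$ as above for $\rho=\ell(Q)/(2K)$. If $N=N(n,K)$ is large,
the two dyadic cubes of side length $2^{-N}\ell(Q)$ containing $x$ and $y$ form a family $\cG(Q)$ as in Lemma~\ref{l.branch}.
Thus $A$ is stable at $sp$.
\end{proof}

If $v\in\varphi+W^{s,p}_0$ solves an equation $\int_Y\cA\cdot D\psi\,dm=0$, $\psi\in W^{s,p}_0$, with $|\cA|\le\Lambda|Dv|^{p-1}$ and
$\cA\cdot Dv\ge\Lambda^{-1}|Dv|^p$, then the first inequality in~\eqref{e.two} follows by taking $\psi=v-H\varphi$.
Thus Theorem~\ref{t.converse} applies as soon as any one such equation has higher integrable solutions, in the sense of~\eqref{e.hi}.
We can now state the main result in full.

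\begin{theorem}\label{t.main}
Let $\Omega\subset\R^n$ be a bounded open set, $E=\R^n\setminus\Omega$, $0<s\le1$ and $1<p<\infty$. The following are equivalent.
\begin{itemize}
\item[(A)] There is an $(s,p)$-polar set $Z$ such that $E\setminus Z$ is stable at $sp$.
\item[(B)] $\Omega$ has the $(s,p)$-higher integrability property~\eqref{e.hi}.
\item[(C)] The conclusion of Theorem~\ref{t.sufficient} holds for every $\Lambda\ge1$.
\item[(D)] There are $q>p$ and a linear projection $T$ of $W^{s,p}(\R^n)$ onto $W^{s,p}_0(\Omega)$ such that
$\|DTu\|_p\le C\|Du\|_p$ and $\|DTu\|_q\le C\|Du\|_q$ for $u\in W^{s,p}$ and $u\in C_c^\infty(\R^n)$, respectively.
\end{itemize}
Moreover, $E$ itself is stable at $sp$ if and only if there is $q>p$ such that~\eqref{e.hi} holds and
$H\varphi-\varphi\in W^{s,q}_0(\Omega)$ for every $\varphi\in C_c^\infty(\R^n)$.
\end{theorem}

\begin{proof}
Condition (A) implies (C) and (D), by Theorems~\ref{t.sufficient} and~\ref{t.proj}. To obtain (B) from (C), take
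\[
u=H\varphi-\varphi,\qquad f=|D\varphi|,\qquad \cA=|D(H\varphi)|^{p-2}D(H\varphi).
\]
Then~\eqref{e.structure} holds with $\Lambda=\Lambda(p)$, by Young's inequality.
Each of (B) and (D) implies (A), by Theorem~\ref{t.converse}. In the first case take $v=H\varphi$, and in the second take
$v=(I-T)\varphi=(I-T)H\varphi$.

If $E$ is stable and $q>p$ is close to $p$, then $u=H\varphi-\varphi$ belongs to $W^{s,q}$, by (C) and the Friedrichs inequality.
Theorem~\ref{t.proj} with $A=E$ gives $u=Tu\in W^{s,q}_0$. The converse is the last claim of Theorem~\ref{t.converse}.
\end{proof}

In the following corollary, the spaces consist of complex-valued functions and $[\cdot,\cdot]_\theta$ denotes complex interpolation.

\begin{corollary}\label{c.interpolation}
Assume that $E$ is $(\alpha,\beta)$-stable. Let $1<p_0,p_1<\infty$, let either $s_0=s_1=1$ or $0<s_0,s_1<1$, and assume that
$\alpha<s_ip_i<\beta$ for $i=0,1$. Then, for $0<\theta<1$,
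\[
[W^{s_0,p_0}_0,W^{s_1,p_1}_0]_\theta=W^{s,p}_0,\qquad\text{where }\
s=(1-\theta)s_0+\theta s_1,\quad\frac1p=\frac{1-\theta}{p_0}+\frac\theta{p_1}.
\]
Conversely, let $\Omega$ be any bounded open set and $0<s\le1$. If $[W^{s,t'}_0,W^{s,t}_0]_{1/2}=W^{s,2}_0$ for some $2<t<\infty$,
then $E$ is stable at $2s$.
\end{corollary}

\begin{proof}
The first identity holds for the corresponding spaces on $\R^n$, and $sp$ lies between $s_0p_0$ and $s_1p_1$. It therefore passes to the
ranges of the common projection $T$ from Theorem~\ref{t.proj}.

For the converse, let $X_\theta=[W^{s,t'}_0,W^{s,t}_0]_\theta$ and $1/q=(1-\theta)/t'+\theta/t$. Then $X_\theta\subset W^{s,q}$ and
$X_{1-\theta}\subset W^{s,q'}$ continuously. The intersection of the two end point spaces is dense in $X_\theta$, so $X_\theta\subset W^{s,q}_0$ by (P1) and (P3).
By interpolation and duality, $D^*D$ maps $X_\theta$ boundedly to $X_{1-\theta}^*$. For $\theta=1/2$ this map is invertible.
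By Sneiberg's theorem it is invertible for $\theta$ near $1/2$, and the inverses agree on the intersections of their domains; see~\cite[Theorem~8.1]{KMM}.
Fix such a $\theta>1/2$, so that $q>2$. For $\varphi\in C_c^\infty(\R^n)$, the functional $-D^*D\varphi$ has norm at most $C\|D\varphi\|_q$ in $X_{1-\theta}^*$.
Its preimage is $H\varphi-\varphi$, where $H$ is taken with $p=2$. The last part of Theorem~\ref{t.main} now applies.
\end{proof}

\section{Hardy inequalities and examples}\label{s.hardy}

We finally compare stability with the $(s,p)$-Hardy inequality
\begin{equation}\label{e.hardy}
\int_\Omega\frac{|u(x)|^p}{d(x,E)^{sp}}\,dx\le C\|Du\|_p^p,\qquad u\in C_c^\infty(\Omega).
\end{equation}
By Fatou's lemma it extends to $W^{s,p}_0$. The next proof is a finite scale version of an argument of Koskela and Zhong~\cite{KZ}.

\begin{theorem}\label{t.hardy}
If~\eqref{e.hardy} holds, then $E$ is stable at $sp$. In particular, $\Omega$ has the $(s,p)$-higher integrability property.
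\end{theorem}

\begin{proof}
We may assume that $sp\le n$. Let $Q$ be a dyadic cube with $\gamma(Q)<\delta$, and let $w$ be as in~\eqref{e.test}. After a dilation, $\ell(Q)=1$.
Fix $N$, and let $\mathcal C$ consist of the dyadic cubes $P\subset Q$ of generation at most $N$ that meet $E$.
If $\delta=\delta(N)$ is small, then the set $\{w<1/2\}$ contains at least half of the measure of each $P\in\mathcal C$.
Moreover, \eqref{e.cutoff} then gives $\|D(\zeta_P(1-w))\|_p^p\le C\ell(P)^{n-sp}$, with $C$ independent of $N$.
Note that $Q\cap\{w<1/2\}\subset\Omega$, and that $\sum_{x\in P\in\mathcal C}\ell(P)^{-sp}\le Cd(x,E)^{-sp}$ for $x\in\Omega$.
For $P\in\mathcal C$, inequality~\eqref{e.hardy} therefore gives
\[
\sum_{P'\in\mathcal C,\ P'\subset P}\ell(P')^{n-sp}\le C\int_{P\cap\{w<1/2\}}\frac{dx}{d(x,E)^{sp}}\le C_1\ell(P)^{n-sp},
\]
where $C_1>1$ is independent of $N$ and $Q$.

Let $a_k$ be the sum of $\ell(P)^{n-sp}$ over the cubes $P\in\mathcal C$ of generation $k$, and let $b_k=a_k+\dots+a_N$.
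Then $b_k\le C_1a_k$, so $b_{k+1}\le(1-1/C_1)b_k$ and $a_N\le C_1(1-1/C_1)^N$.
Fix $\beta>sp$ such that $2^{\beta-sp}(1-1/C_1)<1$. With respect to $E$ and $\beta$ we then have
$\cN(Q)\le2^{N(\beta-sp)}a_N<1$, provided that $N$ was chosen large enough. Thus every saturated cube satisfies
$\gamma(Q)\ge\delta$, and Theorem~\ref{t.lewis} applies.
\end{proof}

In the examples we repeatedly use~\eqref{e.monotone}: a lower bound for $|E\cap2B|/|B|$ gives a lower bound for every $h_\alpha(E,2B)$.

\begin{example}
Let $n\ge2$ and $\Omega=B(0,1)\setminus\Sigma$, where $\Sigma=\{(x',x_n):x_n\ge0,\ |x'|\le x_n^2\}$.
Then $\Omega$ has the $(s,p)$-higher integrability property if and only if $sp\ne n-1$.

Balls that meet $\R^n\setminus B(0,1)$ satisfy $|E\cap2B|\ge c|B|$, so we consider balls $B\subset B(0,1)$ of radius $r$.
If $B$ meets $\Sigma$, then $E\cap2B$ contains a segment of length $r$, and $h_{n-1}(E,2B)\ge c$. This proves stability for $sp>n-1$.

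Let $sp<\beta<n-1$ and $0<\tau<1$. If $\Sigma\cap B\subset\{|x'|\le\tau r\}$, then $h_\beta(E,B)\le C\tau^{n-1-\beta}$.
Otherwise $|E\cap2B|\ge c\tau^{n-1}|B|$. Thus $E$ is again stable at $sp$.

Finally, let $B=B(te_n,t/4)$ with $t\to0$, and let $|Z|=0$. The normalized Lebesgue measure on $E\cap B$ gives mass at most $C\rho/t$ to balls of radius $\rho$,
so $h_{n-1}(E\setminus Z,B)\ge c$. But $h_\alpha(E,2B)\le Ct^{n-1-\alpha}\to0$ for every $\alpha<n-1$. Hence $E\setminus Z$ is not stable at $n-1$.
\end{example}

\begin{example}
Let $sp<n$ and $\kappa>1$. For $N\ge1$, divide $(0,1)^n$ into $N^n$ equal cubes, and remove a closed ball of radius $\rho=N^{-\kappa}/4$ from the center of each.
Place a scaled copy of the resulting set in $K_N=2^{-N}e_1+(0,2^{-N-1})^n$, and let $\Omega$ be the union of these copies.
Then $\Omega$ has the $(s,p)$-higher integrability property if and only if
\begin{equation}\label{e.holes}
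\kappa>\frac n{n-sp},
\end{equation}
whereas the Hardy inequality~\eqref{e.hardy} fails for every $\kappa>1$.

A ball that is not contained in any $K_N$ satisfies $|E\cap2B|\ge c|B|$. We may therefore rescale $K_N$ to the unit cube and consider a ball $B$ of radius $r$ inside it.
If~\eqref{e.holes} holds, choose $\beta>sp$ such that $a=n-\beta-n/\kappa>0$. For $r\ge\rho$, covering by the holes gives
\[
h_\beta(E,B)\le C(1+Nr)^n(\rho/r)^{n-\beta}\le C(\rho/r)^a.
\]
Thus $h_\beta(E,B)\ge\eps$ forces $r\le C(\eps)\rho$, and then $|E\cap2B|\ge c(\eps)|B|$. So $E$ is stable at $sp$.
On the other hand, the union of the holes has capacity at most $CN^n\rho^{n-sp}$, which tends to zero. Let $w$ be a corresponding test function, and fix a nonzero
$\zeta\in C_c^\infty((0,1)^n)$. For $u=\zeta(1-w)$ the right-hand side of~\eqref{e.hardy} stays bounded, while the left-hand side is at least $cN^{sp}$ for large $N$.

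If~\eqref{e.holes} fails, define $r$ by $(Nr)^n(\rho/r)^{n-sp}=c_0$. For a small constant $c_0>0$ we have $r\le1/4$, and $Nr\to\infty$ as $N\to\infty$.
Let $B$ be the ball of radius $r$ at the center of the cube. Then $h_\alpha(E,2B)\le C(\rho/r)^{sp-\alpha}\to0$ for every $\alpha<sp$.
The normalized Lebesgue measure on $E\cap B$ gives a ball of radius $t$ mass at most $C(Nr)^{-n}\min\{1,t/\rho\}^n$ if $t\le1/N$, and at most $C(t/r)^n$ if $1/N\le t\le r$.
Both bounds are at most $C(t/r)^{n-sp}$. Hence $h_{sp}(E\setminus Z,B)\ge c$ whenever $|Z|=0$, and $E\setminus Z$ is not stable at $sp$.
By Theorems~\ref{t.main} and~\ref{t.hardy}, both~\eqref{e.hi} and~\eqref{e.hardy} fail.
\end{example}

\end{document}
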